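\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\bC}{\mathbf C}
\newcommand{\bN}{\mathbf N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Inj}{\operatorname{Inj}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\forces}{\rightsquigarrow}

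\begin{document}

\title{Confined subgroups at a linear scale in higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth of the injectivity radius in covers of a non-uniform higher-rank locally symmetric space with a non-solvable cusp. This class contains all quotients by irreducible lattices of $\Q$-rank at least two, and by all non-uniform lattices in simple Lie groups of real rank at least three. In an infinite-sheeted cover, there is an embedded ball of radius $cR$ within distance $R$ of any given point, for all large $R$. The constant $c>0$ does not depend on the cover. The earlier lower bound, valid for general discrete subgroups, was of order $\log\log\log\log R$. Our result follows from a criterion at a single scale: a subgroup all of whose conjugates of height at most $T^K$ contain a nontrivial element of height at most $T$ has index at most $T^K$.
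\end{abstract}

\maketitle

\section{Introduction}

A discrete subgroup $\Gamma$ of a locally compact group $G$ is called \emph{confined} if one compact subset of $G$ contains a nontrivial element of every conjugate of $\Gamma$. When $G$ is a semisimple Lie group with symmetric space $X$, this means that the injectivity radius
$$
\Inj_\Gamma(x)=\tfrac12\inf\{d(x,\gamma x):1\ne\gamma\in\Gamma\}
$$
is bounded above on $X$. Nontrivial normal subgroups of uniform lattices are the basic examples. A central problem is to understand how large confinement forces a subgroup to be.

The answer depends on the rank. In rank one there are many confined subgroups of infinite covolume, and their size is measured by growth. Gekhtman and Levit \cite{GL} proved that their growth rate exceeds half of that of a lattice. Choi, Gekhtman, Yang and Zheng \cite{CGYZ} established this inequality, and the conservativity of the boundary action, for subgroups confined by a group with contracting elements and purely exponential growth. In a simple Lie group of higher rank, Fr\k{a}czyk and Gelander \cite{FG} proved Margulis' conjecture that confined discrete subgroups are lattices. For subgroups of lattices, see also the work of Boutonnet and Houdayer \cite{BH}.

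Thus the injectivity radius of an infinite-volume higher-rank space is unbounded. Fr\k{a}czyk and Gelander asked for a quantitative version \cite[Remark 1.4(ii)]{FG}: how far must one travel to find an embedded ball of a given radius? Gekhtman, Machado, Solan and Yifrach \cite{GMSY1,GMSY2} showed that within distance $R$ of a base point the injectivity radius reaches $c\log\log\log\log R$, where $c$ depends on the subgroup and on the point. In the other direction, the injectivity radius grows at most linearly, because it is $1$--Lipschitz.

We prove that the linear upper bound is the correct order for all subgroups of a large class of lattices. Throughout, $G$ is a connected center-free semisimple Lie group without compact factors and of real rank at least two, and $\Lambda<G$ is an irreducible non-uniform lattice. By the arithmeticity theorem \cite{Mar}, $G=\bG(\R)^\circ$ for a connected adjoint $\Q$--simple group $\bG\subseteq\SL_d$, and the embedding can be chosen so that $\Lambda$ has finite index in $\bG(\Z)$.

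\begin{defn}
The lattice $\Lambda$ has a \emph{non-solvable cusp} if $\Lambda\cap\bP$ is not virtually solvable for some proper parabolic $\Q$--subgroup $\bP$ of $\bG$.
\end{defn}

\begin{examples}\label{ex}
The following lattices have a non-solvable cusp (Lemma \ref{cusp}).
\begin{itemize}
\item All those of $\Q$--rank at least two, such as $\mathrm{PSL}_n(\Z)$ for $n\ge3$ and $\mathrm{PSp}_{2n}(\Z)$ for $n\ge2$.
\item All non-uniform lattices in simple Lie groups of real rank at least three, including those of $\Q$--rank one.
\end{itemize}
\end{examples}

\subsection{Main applications}

We begin with the geometric statement. Fix a base point $o\in X$.

\begin{thm}\label{geometric}
Assume that $\Lambda$ has a non-solvable cusp. There are $c,C>0$ such that for every subgroup $\Gamma<\Lambda$, every $x\in\Lambda o$ and every $R\ge0$,
$$
\max_{d(x,y)\le R}\Inj_\Gamma(y)\ \ge\ c\min\{R,\log[\Lambda:\Gamma]\}-C .
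$$
In particular, if $\Gamma$ is nontrivial and of infinite index, then for every $x\in X$,
$$
c\ \le\ \liminf_{R\to\infty}\frac1R\max_{d(x,y)\le R}\Inj_\Gamma(y)\ \le\ \limsup_{R\to\infty}\frac1R\max_{d(x,y)\le R}\Inj_\Gamma(y)\ \le\ 1 .
$$
\end{thm}

Write $\Gamma^g=g^{-1}\Gamma g$. Given a finite generating set of $\Lambda$, the injectivity radius of the Schreier graph $\Gamma\backslash\Lambda$ at the vertex $\Gamma g$ is half the least word length of a nontrivial element of $\Gamma^g$.

\begin{thm}\label{schreier}
Assume that $\Lambda$ has a non-solvable cusp, and fix a finite generating set. There are $c,C>0$ such that every ball of radius $R$ in every Schreier graph $\Gamma\backslash\Lambda$ contains a vertex of injectivity radius at least $c\min\{R,\log[\Lambda:\Gamma]\}-C$.
\end{thm}

\begin{rem}
Neither term in the minimum can be improved beyond the constants. The first is limited by the Lipschitz bound, and the second by the exponential volume growth of embedded balls. Both theorems fail in rank one: an infinite normal subgroup of infinite index has a Schreier graph of constant injectivity radius.
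\end{rem}

\subsection{Confinement at a single scale}

As in \cite{CGYZ}, the subgroup being confined need not lie in the group that confines it. We allow any subgroup $H<\bG(\Q)$, discrete or not.

For $g\in\bG(\Q)$, let $\den(g)$ be the least common denominator of the entries of $g$ and $g^{-1}$, and let $\|g\|$ be the larger of their operator norms. We call $\den(g)\|g\|$ the \emph{height} of $g$. The \emph{length} of $g$ and the ball of radius $r$ are
$$
|g|=\log\big(\den(g)\|g\|\big),\qquad B_r=\{g\in\bG(\Q):|g|\le r\}.
$$
Our main theorem tests confinement on one ball, and only on a small fraction of it.

\begin{thm}\label{main}
Assume that $\Lambda$ has a non-solvable cusp. There are a constant $K\ge1$ and probability measures $\nu_r$ on $\Lambda\cap B_{Kr}$, for $r\ge1$, such that for every subgroup $H<\bG(\Q)$ and every $r\ge1$,
$$
\nu_r\big\{g: H^g\cap B_r\ne\{1\}\big\}\ \ge\ e^{-r}
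\quad\Longrightarrow\quad
[\Lambda:H\cap\Lambda]\le e^{Kr}.
$$
\end{thm}

Say that $H$ is \emph{$\epsilon$--linearly confined} by $\Lambda$ if, for all but finitely many $g\in\Lambda$, the group $H^g$ has a nontrivial element of length at most $\epsilon|g|$. Every nontrivial subgroup is $3$--linearly confined. For a small slope, the condition is as rigid as normality.

\begin{cor}\label{linearconf}
In the setting of Theorem \ref{main}, a subgroup of $\bG(\Q)$ that is $(1/K)$--linearly confined by $\Lambda$ contains a finite index subgroup of $\Lambda$.
\end{cor}

Since the measures $\nu_r$ do not depend on $H$, the theorem can also be averaged.

\begin{cor}\label{average}
In the setting of Theorem \ref{main}, the following hold.
\begin{enumerate}
\item If $\Gamma<\Lambda$ has finite index greater than $e^{Kr}$, where $r\ge 1$, then the proportion of cosets $\Gamma g$ with $\Gamma^g\cap B_r\ne\{1\}$ is less than $e^{-r}$.
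\item An invariant random subgroup of $\Lambda$ is almost surely trivial or of finite index.
\end{enumerate}
\end{cor}

We include this corollary because it comes from the same inequality; its conclusions are known. Bounds of type (1) for congruence subgroups are due to \cite{ABBGNRS} and \cite{FL}. Item (2) is the Stuck--Zimmer theorem \cite{SZ}, proved for all non-uniform lattices in \cite{DGGHL}.

\begin{proof}[Proofs of Theorems \ref{geometric}, \ref{schreier} and Corollaries \ref{linearconf}, \ref{average}]
There is $A\ge1$ with $A^{-1}d(o,go)-A\le|g|\le A\,d(o,go)+A$ for all $g\in\Lambda$. Write $x=\lambda o$ with $\lambda\in\Lambda$, and set
$$
r=K^{-1}\min\{R/A-A,\ \log[\Lambda:\Gamma]-1\}.
$$
We may assume $r\ge1$, since the other case is absorbed by $C$. Theorem \ref{main}, applied to $\Gamma^\lambda$, gives $g\in\Lambda\cap B_{Kr}$ with $\Gamma^{\lambda g}\cap B_r=\{1\}$. The point $y=\lambda go$ satisfies $d(x,y)\le R$ and $2\Inj_\Gamma(y)\ge r/A-1$. This proves the first inequality of Theorem \ref{geometric}. The second assertion follows from it and the Lipschitz bound. By \cite{LMR}, word length on $\Lambda$ is comparable to $d(o,go)$ up to additive and multiplicative constants, so the same argument proves Theorem \ref{schreier}.

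If $H$ is $(1/K)$--linearly confined and $r$ is large, then $H^g\cap B_r\ne\{1\}$ for all $g\in\Lambda\cap B_{Kr}$. This gives Corollary \ref{linearconf}.

Finally, let $\eta$ be a conjugation-invariant probability measure on the subgroups of $\Lambda$. Integrating Theorem \ref{main} against $\eta$ gives
$$
\eta\big\{\Gamma:[\Lambda:\Gamma]>e^{Kr},\ \Gamma\cap B_r\ne\{1\}\big\}<e^{-r}.
$$
For Corollary \ref{average}(1), take $\eta$ to be the law of $\Gamma^g$ for a uniformly random coset $\Gamma g$. For (2), restrict to subgroups of infinite index and let $r\to\infty$.
\end{proof}

The bound of \cite{GMSY1} holds for all discrete subgroups of infinite covolume in a higher-rank simple Lie group. Ours does not, and we leave the following open.

\begin{quest}
Does Theorem \ref{geometric} hold for uniform lattices, or for lattices such as $\mathrm{PSL}_2(\Z[\sqrt2])$ whose cusps are all solvable? Is the growth linear for every discrete subgroup of infinite covolume in a higher-rank simple Lie group?
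\end{quest}

\subsection{Ingredients in the proofs and organization of the paper}

We call an element of $H^g$ a \emph{loop} of $H$ at $g$. The proof improves the loops three times, multiplying their length by a constant each time. It does not use stationary measures, factor theorems or property (T).

\medskip\noindent\textbf{Recurrence along unipotent subgroups.}
There are $e^{O(r)}$ candidates for a loop of length $r$. A unipotent element has exponentially many powers of length $O(r)$. Hence the same loop $\gamma$ must occur at two points $a$ and $ah^i$ at distance $O(r)$, and comparing them produces a commutator in $H$. This is the source of the linear rate.

Applying the pigeonhole principle to a confining set in order to obtain commutators is the idea behind the commutator lemma of Le Boudec and Matte Bon \cite{LBMB}. Passing to unipotent elements by commutators and the Bruhat decomposition is classical for normal subgroups. It was used for characters by Bekka \cite{Bek} and in \cite{DGGHL}, and for recurrent subgroups of Chevalley groups by Glasner and Lederle \cite{GlL}. The new point here is to carry out every step with an exponentially large confining set, inside a ball of proportional radius.

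\medskip\noindent\textbf{The role of the cusp.}
To make the commutator lie in a parabolic subgroup $\bP$, we need exponentially many short elements of $\bP\cap\gamma\bP\gamma^{-1}$. In $\Q$--rank at least two, there are unipotent ones. In $\Q$--rank one, this intersection is a Levi subgroup, and we replace recurrence by a count of its cosets. This is where the cusp must be non-solvable.

\medskip\noindent\textbf{A guide to the sections.}
Section \ref{prelim} collects the counting tools. Section \ref{prelude} illustrates the commutators in $\SL_3(\Z)$. In Section \ref{loops} we pass from arbitrary loops to generic, then parabolic, then unipotent ones. Section \ref{index} bounds the index of a group with enough unipotent loops, and Section \ref{completion} finishes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

It suffices to prove Theorem \ref{main} for $\bG(\Z)$. Indeed, write $\bG(\Z)=\bigsqcup_t\Lambda t$ with all $|t|\le r_0$, and push the measure $\nu_{r+2r_0}$ forward by $\lambda t\mapsto\lambda$. If $H^\lambda$ meets $B_r$ nontrivially, then $H^{\lambda t}$ meets $B_{r+2r_0}$ nontrivially, so the theorem for $\Lambda$ follows.

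From now on $\Lambda=\bG(\Z)$. Constants, explicit or implicit in $O(\cdot)$, depend only on $\bG\subseteq\SL_d$ and on choices fixed once and for all. They never depend on $r$ or $H$. By a polynomial we mean a polynomial in the matrix entries with rational coefficients. We use standard facts on algebraic and arithmetic groups from \cite{BT,PR}.

\subsection{Lengths}

We have $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$. Multiplication by elements of $\Lambda$ does not change $\den$.

\begin{lem}\label{heights}
The following hold for $s\ge1$.
\begin{enumerate}
\item $\sharp B_s\le e^{O(s)}$.
\item Fix a polynomial $f$ and a $\Q$--morphism $\varphi:\{f\ne0\}\cap\bG\to\bG$. If $\gamma\in B_s$ and $f(\gamma)\ne0$, then $|\varphi(\gamma)|=O(s)$.
\item If $u_1,\dots,u_j\in\Lambda\cap B_s$ lie in one unipotent subgroup, then $|u_1\cdots u_j|=O(s+\log j)$.
\item If $u\in B_s$ is unipotent, then $u^q\in\Lambda$ and $|u^q|=O(s)$ for some $q\ge1$.
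\end{enumerate}
\end{lem}

\begin{proof}
For $g\in B_s$, the integer $\den(g)$ and the entries of the integral matrix $\den(g)g$ are at most $e^s$ in absolute value. This gives (1). It also gives (2), because the entries of $\varphi^{\pm1}$ are polynomials divided by a power of $f$.

For (3), expand $\prod(1+(u_i-1))$. Any product of $d$ of the matrices $u_i-1$ vanishes, so the norm is at most $d(2je^s)^d$. The same applies to the inverse. For (4), use $u^q=\sum_{k<d}\binom qk(u-1)^k$ with $q=d!\,\den(u)^d$.
\end{proof}

\subsection{Parabolic subgroups}\label{parabolic}

Let $\bP=\bL\bU$ be a Levi decomposition over $\Q$ of a maximal proper parabolic $\Q$--subgroup. The absolute simple roots that are not roots of $\bL$ form a single Galois orbit, which we denote by $\Sigma$ (see \cite{Ti66}). By a \emph{factor} of $\bL$ we mean a $\Q$--almost simple connected normal subgroup of $[\bL,\bL]$.

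\begin{lem}\label{cusp}
The lattice $\Lambda$ has a non-solvable cusp if and only if, for some such $\bP$, the group $\bL$ has a factor $\bM$ with $\bM(\R)$ non-compact. This holds for the lattices in Examples \ref{ex}. In $\Q$--rank at least two, $\bM$ can be chosen $\Q$--isotropic.
\end{lem}

\begin{proof}
If $\bM(\R)$ is non-compact, then its lattice $\bM\cap\Lambda$ is not virtually solvable. If $[\bL,\bL](\R)$ is compact, then $\bP\cap\Lambda$ has finite image in the adjoint group of $\bL$, so it is virtually solvable. This proves the equivalence. In $\Q$--rank at least two, $[\bL,\bL]$ is $\Q$--isotropic, and so is one of its factors.

Now let $G$ be simple, and suppose that $[\bL,\bL](\R)$ is compact. Then $\bP$ is a minimal parabolic subgroup over $\R$, and the real rank of $G$ is the number of orbits of complex conjugation on $\Sigma$. We show that this is at most two.

If $G$ is absolutely simple, then either $\sharp\Sigma\le2$, or $\Sigma$ consists of the three outer nodes of $D_4$. In the latter case the central node is a root of $\bL$, so $G$ is not quasi-split. This excludes real rank three, since $\mathfrak{so}(5,3)$ is quasi-split. If $G$ is complex, then $[\bL,\bL]$ is trivial and $\Sigma$ is the whole diagram. Its components must then have type $A_1$ or $A_2$.
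\end{proof}

Fix $\bP=\bL\bU$ and $\bM$ as in the lemma, with $\bM$ isotropic if the $\Q$--rank is at least two. Let $\bP^-=\bL\bU^-$ be the opposite parabolic subgroup. Everything we prove for $(\bP,\bL,\bM)$ applies equally to $(\bP^-,\bL,\bM)$.

Write $x\mapsto\bar x$ for the projection $\bP\to\bL$. Let $\bC$ be the centralizer of $\bM$ in $\bL$. It is normal in $\bL$, and $\bL/\bC$ is the adjoint group of $\bM$. Set $V=\bU/[\bU,\bU]$. This is a vector space over $\Q$, on which $\bP$ acts through $\bL$.

\begin{lem}\label{nofixed}
The $\bM$--module $V$ has no nonzero trivial quotient.
\end{lem}

\begin{proof}
Over $\overline\Q$, the $\bL$--module $V$ is a direct sum of irreducible modules $V_\sigma$ with lowest weights $\sigma\in\Sigma$ \cite{ABS}. They are pairwise non-isomorphic and are permuted transitively by the Galois group. So $V$ is irreducible over $\Q$, and the submodule of $\bM$--fixed vectors is $0$ or $V$.

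Suppose that it is $V$. An $\bM$--invariant complement of $[\mathfrak u,\mathfrak u]$ generates the Lie algebra $\mathfrak u$, so $\bM$ acts trivially on $\mathfrak u$ and on its dual $\mathfrak u^-$. These two algebras generate a nonzero ideal defined over $\Q$, hence all of $\mathfrak g$. This is impossible, as $\bG$ is adjoint. The lemma now follows from complete reducibility.
\end{proof}

We next define a nonempty open set $\Omega\subseteq\bG$ of \emph{generic} elements. Choose a minimal parabolic $\Q$--subgroup $\bP_0\subseteq\bP$ and a maximal $\Q$--split torus in $\bP_0\cap\bL$. Let $\bU_0$ be the unipotent radical of $\bP_0$, and let $w\in\bG(\Q)$ represent the longest element of the Weyl group of that torus. The map $(u,p)\mapsto uwp$ is an isomorphism from $\bU_0\times\bP_0$ onto an open subset of $\bG$.
\begin{itemize}
\item In $\Q$--rank at least two, set $\Omega=\bU_0w\bP_0$.
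\item In $\Q$--rank one, $\bP=\bP_0$ and $w$ normalizes $\bL$. Fix $x_0\in\bM(\Q)\setminus\bC$, and set
$$
\Omega=\{uwlu':\ u,u'\in\bU,\ l\in\bL,\ \ l^{-1}w^{-1}x_0wl\,x_0^{-1}\notin\bC\}.
$$
If this were empty, every conjugate of $w^{-1}x_0w$ in $\bL/\bC$ would equal the image of $x_0$. That image would then be a nontrivial central element of an adjoint group.
\end{itemize}
Choose polynomials $f_+,f_-,f_0$, none identically zero on $\bG$, as follows. The polynomial $f_+$ vanishes on $\bG\setminus\Omega$. The polynomial $f_-$ plays the same role for $\bP^-$. The polynomial $f_0$ vanishes on $\bG\setminus\bU^-\bP$. Let $D\ge1$ bound their degrees.

\subsection{Recurrence along unipotent subgroups}

Fix a unipotent $\Q$--subgroup $\bN$ of $\bG$, and put $E_s=\bN\cap\Lambda\cap B_s$.

\begin{lem}\label{folner}
For each $s\ge1$ there is a nonempty set $F_s\subseteq\bN\cap\Lambda\cap B_{O(s)}$ with $\sharp(F_sE_s)\le2\,\sharp F_s$.
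\end{lem}

\begin{proof}
By Lemma \ref{heights}(1) and (3), $\sharp E_s^J\le e^{O(s+\log J)}$. This is less than $2^J$ for a suitable $J=O(s)$. Hence $\sharp E_s^{j+1}\le2\,\sharp E_s^j$ for some $0\le j<J$. Take $F_s=E_s^j$.
\end{proof}

\begin{lem}\label{recurrence}
There is $C_0\ge 1$ with the following property. Let $t\ge1$ and $s\ge C_0t$, and let $A\subseteq F_s$ satisfy $\sharp A\ge e^{-t}\,\sharp F_s$. Then for every $h\in E_t$ there are $a\in A$ and $i\ge1$ with $ah^i\in A$ and $|h^i|\le s$.
\end{lem}

\begin{proof}
Let $J=\lfloor2e^t\rfloor$. By Lemma \ref{heights}(3), $|h^i|\le C_0t$ for $0\le i\le J$. So the $J+1$ sets $Ah^i$ lie in $F_sE_s$. Their cardinalities add up to more than $2\,\sharp F_s$, so two of them intersect.
\end{proof}

\subsection{Escape from subvarieties}

Let $\mathbf H$ be $\bG$ or $\bM$. The group $\Delta=\mathbf H\cap\Lambda$ is a finitely generated lattice in $\mathbf H(\R)$. Let $\mu_{\mathbf H}$ be the uniform measure on a finite symmetric generating set of $\Delta$ containing $1$. Then $\mu_{\mathbf H}^{*n}$ is supported in $B_{O(n)}$.

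Estimates of the next type are well known; compare \cite{BG,GN}. We need uniformity in the polynomial, so we give a proof. It combines Furstenberg's proof of the Borel density theorem with an induction of Bourgain and Gamburd.

\begin{lem}\label{escape}
For every $k$ there are $c,C>0$ such that
$$
\mu_{\mathbf H}^{*n}\{g:f(g)=0\}\le Ce^{-cn}
$$
for all $n\ge1$ and all polynomials $f$ of degree at most $k$ that are not identically zero on $\mathbf H$.
\end{lem}

\begin{proof}
Write $\mu=\mu_{\mathbf H}$. Let $W$ be the $\Q$--vector space of restrictions to $\mathbf H$ of polynomials of degree at most $k$, with $\mathbf H$ acting by right translation. Let $\mathcal Y$ be the set of subspaces of $W$ that are not $\mathbf H$--invariant. Denote by $\theta$ the norm of the averaging operator of $\mu$ on $\ell^2(\mathcal Y)$.

\textbf{1. We have $\theta<1$.} Choose an $\R$--almost simple factor $\mathbf H_1$ of $\mathbf H$ with $\mathbf H_1(\R)$ non-compact. Let $W'$ be the quotient of the exterior algebra of $W\otimes\R$ by its $\mathbf H_1$--fixed vectors. By complete reducibility, $W'$ has no nonzero $\mathbf H_1$--fixed vector.

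The stabilizer of $Y\in\mathcal Y$ is a proper $\Q$--subgroup of the $\Q$--almost simple group $\mathbf H$, so it does not contain $\mathbf H_1$. Thus the Pl\"ucker vector of $Y$ has nonzero image in $W'$. This defines a $\Delta$--equivariant map $\mathcal Y\to\mathbb P(W')$.

Suppose that $\theta=1$. As $\mu$ is symmetric and charges $1$, there are almost invariant unit vectors in $\ell^2(\mathcal Y)$. Their squares are almost invariant probability measures. Pushing them forward and taking a limit gives a $\Delta$--invariant probability measure on $\mathbb P(W')$. Averaging over $\mathbf H(\R)/\Delta$ makes it $\mathbf H(\R)$--invariant.

Every orbit of a one-parameter unipotent group in $\mathbb P(W')$ converges. By Poincar\'e recurrence, such a group fixes almost every line, and it acts trivially on each line that it fixes. Finitely many such groups generate a Zariski dense subgroup of $\mathbf H_1$. We obtain a nonzero $\mathbf H_1$--fixed vector in $W'$, a contradiction.

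\textbf{2. Induction on the dimension.} Let $p_j(n)$ be the supremum of $\mu^{*n}\{g:gv\in Y\}$ over all $v\in W$ and all subspaces $Y$ of dimension at most $j$ that do not contain $\mathbf H(\Q)v$. Then $p_0=0$. If $Y$ is invariant, the event is empty.

Otherwise, let $a,a',b$ be independent, with $a,a'$ of law $\mu^{*n}$ and $b$ of law $\mu^{*n'}$. The probability that $a^{-1}Y=a'^{-1}Y$ is at most $\theta^{2n}$. By the Cauchy--Schwarz inequality in $b$,
$$
\mathrm{Prob}(abv\in Y)^2\le\mathrm{Prob}(bv\in a^{-1}Y\cap a'^{-1}Y)\le\theta^{2n}+p_{j-1}(n').
$$
Hence $p_j(n+n')^2\le\theta^{2n}+p_{j-1}(n')$, and each $p_j$ decays exponentially. To conclude, take $v=f$ and let $Y$ be the space of functions vanishing at $1$.
\end{proof}

\subsection{Forcing}

The following language lets us compose the steps of the proof.

\begin{defn}
A \emph{graded property} is an increasing family $\mathsf A=(\mathsf A_r)_{r\ge1}$ of sets of subgroups of $\bG(\Q)$. It is \emph{stable} if $H^g\in\mathsf A_r$ with $g\in\Lambda\cap B_s$ implies $H\in\mathsf A_{r+2s}$.

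We say that $\mathsf A$ \emph{forces} $\mathsf B$, and write $\mathsf A\forces\mathsf B$, if there are $K\ge1$ and probability measures $\nu_r$ on $\Lambda\cap B_{Kr}$ such that, for all $r\ge1$ and all $H$,
$$
\nu_r\{g:H^g\in\mathsf A_r\}\ge e^{-r}\quad\Longrightarrow\quad H\in\mathsf B_{Kr}.
$$
\end{defn}

\begin{lem}\label{forcing}
\begin{enumerate}
\item If $\mathsf A\forces\mathsf B$ and $\mathsf B\forces\mathsf C$, then $\mathsf A\forces\mathsf C$.
\item Suppose that $\mathsf A\forces\mathsf B$ and $\mathsf A\forces\mathsf B'$. If $\mathsf B$ is stable and $\mathsf B_r\subseteq\mathsf A_r$ for all $r$, then $\mathsf A\forces\mathsf B\cap\mathsf B'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Let $(K,\nu)$ and $(K',\nu')$ witness the two relations, and put $s=K(r+1)$. Use the law of $g'g$, where $g'$ and $g$ are independent with laws $\nu'_s$ and $\nu_{r+1}$. Suppose that $H^{g'g}\in\mathsf A_r$ with probability at least $e^{-r}$. The set of $g'$ for which the conditional probability is at least $e^{-r-1}$ then has mass at least
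$$
e^{-r}-e^{-r-1}\ge e^{-r-1}\ge e^{-s}.
$$
For these $g'$ we have $H^{g'}\in\mathsf B_s$. Hence $H\in\mathsf C_{K's}$.

(2). Let $(K,\nu)$ witness $\mathsf A\forces\mathsf B'$. If $\nu_r\{g:H^g\in\mathsf B_r\}\ge e^{-r}$, then $H\in\mathsf B'_{Kr}$, and $H\in\mathsf B_{(2K+1)r}$ by stability. So $\mathsf B\forces\mathsf B\cap\mathsf B'$, and (1) applies.
\end{proof}

We shall use four graded properties of a subgroup $H$.
\begin{itemize}
\item[$\mathsf N_r$:] $H\cap B_r\ne\{1\}$.
\item[$\mathsf Z_r$:] Every polynomial of degree at most $D$ that vanishes on $H\cap B_r$ vanishes on $\bG$.
\item[$\mathsf P_r$:] There is $\delta\in H\cap\bP\cap B_r$ with $\bar\delta\notin\bC$.
\item[$\mathsf U_r$:] The image of $H\cap\bU\cap B_r$ spans $V$.
\end{itemize}
Write $\mathsf U^+=\mathsf U$, and let $\mathsf U^-$ be its analogue for $\bP^-$.

\section{Prelude: the commutators in $\SL_3(\Z)$}\label{prelude}

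This section is an illustration and is not used later. Suppose that $\gamma\in\SL_3(\Z)\cap B_r$ is a loop of $H$ at each point of a set $A$ of upper unitriangular matrices, and that Lemma \ref{recurrence} applies to $A$.

Write $\gamma e_1=(x,y,z)^T$, and assume that $z\ne0$. The matrix
$$
h=\begin{pmatrix}1&z&-y\\0&1&0\\0&0&1\end{pmatrix}
$$
has length $O(r)$ and fixes both $e_1$ and $\gamma e_1$. The lemma gives $a$ and $ah^i$ in $A$. So $H$ contains $a\gamma^{-1}h^i\gamma h^{-i}a^{-1}$, which fixes $e_1$.

The second commutator starts from a loop $\delta$ that fixes $e_1$. In block form,
$$
\delta=\begin{pmatrix}1&*\\0&\bar\delta\end{pmatrix},\quad
v=\begin{pmatrix}1&\xi\\0&I\end{pmatrix}
\quad\Longrightarrow\quad
v^i\delta v^{-i}\delta^{-1}=\begin{pmatrix}1&i\,\xi(I-\bar\delta^{-1})\\0&I\end{pmatrix}.
$$
In both computations $i$ may be exponentially large in $r$, but the resulting length is still $O(r)$. The next section ensures that the commutators are nontrivial, and that there are enough of them.

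\section{From arbitrary loops to unipotent loops}\label{loops}

We prove that $\mathsf N\forces\mathsf Z\forces\mathsf P\forces\mathsf U$. Each step begins with the same observation. If a random $g$ carries a loop of a given kind in $B_r$ with probability at least $e^{-r}$, then a single such loop $\gamma$ satisfies $g\gamma g^{-1}\in H$ with probability at least $e^{-r}/\sharp B_r$. Fix $C_1\ge1$ so that
\begin{equation}\label{popular}
e^{-r}/\sharp B_r\ge e^{-C_1r}\qquad\text{for all }r\ge1.
\end{equation}

\subsection{Generic loops}

\begin{prop}\label{generic}
$\mathsf N\forces\mathsf Z$.
\end{prop}

\begin{proof}
Let $\rho$ be the representation of $\bG$ by right translation on the space $W$ of restrictions to $\bG$ of polynomials of degree at most $D$. We use the measure $\mu_{\bG}^{*n}$, where $n=\lceil C_2r\rceil$ and $C_2$ is a large constant.

Suppose that $H^g\in\mathsf N_r$ with probability at least $e^{-r}$. By (\ref{popular}) there is $1\ne\gamma\in B_r$ such that $g\gamma g^{-1}\in H$ with probability at least $e^{-C_1r}$. These elements lie in $B_s$ for some $s=O(r)$. Let $\mathcal A\subseteq\End(W)$ be the algebra generated by $\rho(H\cap B_s)$.

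Let $\ell$ be a linear form on $\End(W)$ that vanishes on $\mathcal A$. The function $g\mapsto\ell(\rho(g\gamma g^{-1}))$ is given by a polynomial of bounded degree, and it vanishes with probability at least $e^{-C_1r}$. If $C_2$ is large enough, Lemma \ref{escape} shows that it vanishes identically.

Hence $\mathcal A$ contains the images of all $\bG(\Q)$--conjugates of $\gamma$. It also contains their inverses, being finite-dimensional. These conjugates generate a Zariski dense subgroup, because $\bG$ is adjoint and $\Q$--simple. So $\mathcal A$ contains $\rho(\bG(\Q))$.

The algebra $\mathcal A$ is spanned by products of at most $k=\dim\End(W)$ generators, hence by $\rho(H\cap B_{ks})$. For $f\in W$, the value $f(x)=(\rho(x)f)(1)$ is linear in $\rho(x)$. Thus, if $f$ vanishes on $H\cap B_{ks}$, it vanishes on $\bG(\Q)$ and therefore on $\bG$. That is, $H\in\mathsf Z_{ks}$.
\end{proof}

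\subsection{Parabolic loops}

\begin{prop}\label{parloops}
$\mathsf Z\forces\mathsf P$.
\end{prop}

A group in $\mathsf Z_r$ contains some $\gamma\in B_r$ with $f_+(\gamma)\ne0$. Such an element lies in $\Omega$, and its Bruhat coordinates have length $O(r)$ by Lemma \ref{heights}(2).

\begin{proof}[Proof in $\Q$--rank at least two]
We use the uniform measure on the set $F_s\subseteq\bU_0\cap\Lambda$ of Lemma \ref{folner}. Here $s=C_2r$ and $C_2$ is a large constant.

Suppose that $H^a\in\mathsf Z_r$ with probability at least $e^{-r}$. Then there is $\gamma=uwp\in\Omega\cap B_r$, with $|u|=O(r)$, such that
$$
A=\{a\in F_s:a\gamma a^{-1}\in H\}
$$
has density at least $e^{-C_1r}$ in $F_s$.

Since $\bM$ is isotropic, it contains a nontrivial rational element $y$ of the unipotent group $w^{-1}\bU_0w$ opposite to $\bU_0$. This element is fixed independently of $\gamma$. No positive power of $y$ lies in $\bP_0$. By Lemma \ref{heights}(4), some power
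$$
h=uwy^qw^{-1}u^{-1}\qquad(q\ge1)
$$
lies in $\bU_0\cap\Lambda$ and has length $O(r)$, with a constant independent of $C_2$. If $C_2$ is large enough, Lemma \ref{recurrence} gives $a\in A$ and $i\ge1$ with $ah^i\in A$ and $|h^i|\le s$. Then $H$ contains
$$
\delta=(a\gamma a^{-1})^{-1}(ah^i\gamma h^{-i}a^{-1})
=a(\gamma^{-1}h^i\gamma)h^{-i}a^{-1}
=(ap^{-1})\,y^{qi}\,(ph^{-i}a^{-1}).
$$
This element has length $O(r)$ and lies in $\bP_0y^{qi}\bP_0\subseteq\bP$.

The group $\bM_0=\bM\cap\bP_0$ is parabolic in $\bM$, so it is its own normalizer in $\bM$. It is normalized by the image of $\bP_0$ in $\bL$, but not by $y^{qi}\in\bM\setminus\bM_0$. Hence $\bar\delta$ does not normalize $\bM_0$. In particular $\bar\delta\notin\bC$.
\end{proof}

\begin{proof}[Proof in $\Q$--rank one]
We use the law of $bm$, where $b$ is uniform in $F_s\subseteq\bU\cap\Lambda$ and $m$ is independent of $b$ with law $\mu_{\bM}^{*n}$. The parameters $n$ and $s$ are both $O(r)$ and will be chosen below, in this order.

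Suppose that $H^{bm}\in\mathsf Z_r$ with probability at least $e^{-r}$. Then there is $\gamma=uwlu'\in\Omega\cap B_r$, with $|u|\le C_2r$, such that
$$
\mathcal S=\{(b,m):\ b\in F_s,\ m\in\operatorname{supp}\mu_{\bM}^{*n},\ \ bm\gamma(bm)^{-1}\in H\}
$$
has probability at least $e^{-C_1r}$.

\textbf{1. Counting cosets.} Define
$$
\kappa(b,m)=b\cdot mum^{-1}\in\bU(\Q).
$$
This element records the coset $bmu\bL$. We claim that it takes few values.

Since $\bU\cap\Lambda$ is cocompact in $\bU(\R)$, we can write $mum^{-1}=vt$, with $v\in\bU\cap\Lambda$ and $t$ in a fixed compact set. We have $\den(t)=\den(u)$, so $t\in B_{C_3r}$ for a constant $C_3$ \emph{independent of $n$}. Moreover $|v|=O(r+n)$. Given $n$, choose $s=O(r+n)$ so that always $v\in E_s$.

Then $\kappa$ takes its values in $F_sE_sB_{C_3r}$. This set has at most $2\,\sharp B_{C_3r}\,\sharp F_s$ elements. So for some value $\kappa_0$, the set $\mathcal S_0=\mathcal S\cap\kappa^{-1}(\kappa_0)$ has probability at least $e^{-C_4r}/\sharp F_s$, where $C_4$ is independent of $n$ and $s$. On $\mathcal S_0$, the coordinate $m$ determines $b$. Therefore the projection $A$ of $\mathcal S_0$ to the second coordinate satisfies
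\begin{equation}\label{manym}
\mu_{\bM}^{*n}(A)\ge e^{-C_4r}.
\end{equation}

\textbf{2. The commutator.} Let $(b_1,m_1),(b_2,m_2)\in\mathcal S_0$. Put $g_j=b_jm_j$ and $x=m_1^{-1}m_2$. Since $g_ju=\kappa_0m_j$, we have $g_j\gamma g_j^{-1}=\kappa_0m_jwlu'g_j^{-1}$. Hence $H$ contains
$$
\delta=(g_1\gamma g_1^{-1})^{-1}(g_2\gamma g_2^{-1})
=g_1u'^{-1}l^{-1}(w^{-1}xw)\,l\,u'g_2^{-1}.
$$
This element lies in $\bP$, because $w$ normalizes $\bL$, and
$$
\bar\delta=m_1\big(l^{-1}w^{-1}xwl\,x^{-1}\big)m_1^{-1}.
$$

Fix $m_1\in A$, and regard the right-hand side as a function of $m_2\in\bM$. It lies in $\bC$ exactly when it acts trivially on the Lie algebra of $\bM$. This condition is a system of polynomial equations of bounded degree in $m_2$. By the definition of $\Omega$, one of these equations fails at $m_2=m_1x_0$.

Now take $n=\lceil C_5r\rceil$ with $C_5$ large. By Lemma \ref{escape} and (\ref{manym}), that equation also fails at some $m_2\in A$. The corresponding $\delta$ has length $O(r)$ and satisfies $\bar\delta\notin\bC$.
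\end{proof}

\subsection{Unipotent loops}

\begin{prop}\label{uniloops}
$\mathsf P\forces\mathsf U$.
\end{prop}

\begin{proof}
Fix $h_1,\dots,h_k\in\bU\cap\Lambda$ whose images $v_1,\dots,v_k$ span $V$. We use the law of $mb$, where $m$ has law $\mu_{\bM}^{*n}$ and $b$ is independent and uniform in $F_s\subseteq\bU\cap\Lambda$. Here $n=s=\lceil C_2r\rceil$ and $C_2$ is a large constant.

Suppose that $H^{mb}\in\mathsf P_r$ with probability at least $e^{-r}$. Then there is $\delta\in\bP\cap B_r$, with $\bar\delta\notin\bC$, such that $mb\delta(mb)^{-1}\in H$ with probability at least $\epsilon=e^{-C_1r}$. Let $A$ be the set of $m\in\operatorname{supp}\mu_{\bM}^{*n}$ for which
$$
A_m=\{b\in F_s:mb\delta(mb)^{-1}\in H\}
$$
has density at least $\epsilon/2$ in $F_s$. Then $\mu_{\bM}^{*n}(A)\ge\epsilon/2$.

Let $m\in A$ and $1\le j\le k$. Lemma \ref{recurrence} gives $b$ and $bh_j^i$ in $A_m$, with $i\ge1$ and $|h_j^i|\le s$. So $H$ contains
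$$
mb\,(h_j^i\delta h_j^{-i}\delta^{-1})\,(mb)^{-1}\in\bU .
$$
This element has length at most $Kr$ for a constant $K$, and its image in $V$ is $i\cdot m(1-\bar\delta)v_j$.

Let $V_0$ be the span of the image of $H\cap\bU\cap B_{Kr}$. We have shown that $m(1-\bar\delta)v_j\in V_0$ for all $m\in A$ and all $j$. Apply Lemma \ref{escape} to the functions $m\mapsto\ell(m(1-\bar\delta)v_j)$, where $\ell$ is a linear form vanishing on $V_0$. For $C_2$ large, they vanish identically on $\bM$. Thus $V_0$ contains the $\bM$--submodule $V_1$ generated by $(1-\bar\delta)V$.

It remains to show that $V_1=V$. As $V_1\supseteq(1-\bar\delta)V$, the element $\bar\delta$ preserves $V_1$ and acts trivially on $V/V_1$. So the commutators $\bar\delta x\bar\delta^{-1}x^{-1}$, for $x\in\bM$, lie in the kernel of the action of $\bM$ on $V/V_1$. They form a connected set containing $1$, and this set is not a single point because $\bar\delta\notin\bC$. Hence the kernel is an infinite normal $\Q$--subgroup of $\bM$, and so it is all of $\bM$. Lemma \ref{nofixed} gives $V_1=V$.
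\end{proof}

\section{A polynomial bound on the index}\label{index}

Let $\widetilde\bG\subseteq\SL_{d'}$ be the simply connected cover of $\bG$, and put $\widetilde\Lambda=\widetilde\bG(\Z)$ and $\mathcal K_p=\widetilde\bG(\Z_p)$. The covering map identifies the Lie algebras, and identifies $\bU$ and $\bU^-$ with their lifts. The image of $\widetilde\Lambda$ is commensurable with $\Lambda$.

We use two known theorems. Both apply because $\bG$ is $\Q$--simple, $\Q$--isotropic and of real rank at least two.

\begin{thm}\label{RV}
A subgroup of $\widetilde\Lambda$ that contains finite index subgroups of $\bU\cap\widetilde\Lambda$ and of $\bU^-\cap\widetilde\Lambda$ has finite index in $\widetilde\Lambda$.
\end{thm}

This goes back to Tits, Vaserstein, Raghunathan and Venkataramana; see \cite{Ti76,Rag92,Ven}. As stated, it is also a special case of the main theorem of Benoist and Miquel \cite{BM}, since such a subgroup is Zariski dense and contains an irreducible horospherical lattice.

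\begin{thm}\label{CSP}
The natural map from the profinite completion of $\widetilde\Lambda$ to $\prod_p\mathcal K_p$ is surjective and has finite kernel.
\end{thm}

Surjectivity is the strong approximation theorem \cite{PR}. Finiteness of the kernel is Raghunathan's solution of the congruence subgroup problem for isotropic groups \cite{Rag76,Rag86}; see also \cite[\S7]{PrR}. We need Theorem \ref{CSP} only to bound the index. The results on subgroups of infinite index do not depend on it.

Choose a basis $X_1,\dots,X_k$ of $\mathfrak u(\Q)\oplus\mathfrak u^-(\Q)$, with each $X_i$ in one of the two summands. Scale it so that $X_i$ and $\exp X_i$ are integral $d'\times d'$ matrices, and so that $\exp X_i$ maps into $\Lambda$. For $q\ge1$, set
$$
\Theta(q)=\langle\exp(qX_1),\dots,\exp(qX_k)\rangle<\widetilde\Lambda .
$$

\begin{lem}\label{polyindex}
$[\widetilde\Lambda:\Theta(q)]\le(2q)^{O(1)}$.
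\end{lem}

\begin{proof}
The intersections of $\Theta(q)$ with $\bU$ and $\bU^-$ are Zariski dense in these groups, hence are lattices in their real points. So $\Theta(q)$ has finite index by Theorem \ref{RV}.

Let $\Theta_p(q)$ be the closed subgroup of $\mathcal K_p$ generated by the groups $\exp(q\Z_pX_i)$. The closure of $\Theta(q)$ in $\prod_p\mathcal K_p$ contains $\exp(q\widehat\Z X_i)$, so it equals $\prod_p\Theta_p(q)$. By Theorem \ref{CSP},
$$
[\widetilde\Lambda:\Theta(q)]\le C\prod_p[\mathcal K_p:\Theta_p(q)].
$$
If $p\nmid q$, then $\Theta_p(q)=\Theta_p(1)$. These primes contribute at most the constant $[\widetilde\Lambda:\Theta(1)]$.

To treat the other primes, we construct a basis of $\mathfrak g$. Start from the span of the $X_i$, and repeatedly add its images under the maps $\Ad\exp(qX_i)$. After at most $\dim\mathfrak g$ steps we reach a subspace invariant under these maps, and hence under each $\operatorname{ad}X_i$. The $X_i$ generate $\mathfrak g$, so this subspace is a nonzero ideal defined over $\Q$, and therefore equals $\mathfrak g$.

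Thus $\mathfrak g$ has a basis of elements $Y_\alpha=q\Ad(g_\alpha)X_{i_\alpha}$, where each $g_\alpha$ is a product of at most $\dim\mathfrak g$ of the elements $\exp(qX_i)$. Let $\mathfrak g_\Z$ be the lattice of integral matrices in $\mathfrak g$. The $Y_\alpha$ span a sublattice whose index $I$ satisfies $q\mid I$ and $I\le(2q)^{O(1)}$. Moreover $\exp(\Z_pY_\alpha)\subseteq\Theta_p(q)$.

Fix $p\mid q$, and let $a\ge1$ be the $p$--adic valuation of $I$. Write $\mathcal K_p(j)$ for the kernel of reduction modulo $p^j$. We claim that $\Theta_p(q)\supseteq\mathcal K_p(2a+2)$.

Let $j\ge2a+2$ and $x\in\mathcal K_p(j)$. Then $\log x\in p^j\mathfrak g_\Z\otimes\Z_p$, and $x\equiv1+\log x$ modulo $p^{j+1}$. Write $\log x=\sum t_\alpha Y_\alpha$ with $t_\alpha\in p^{j-a}\Z_p$. Expanding the exponentials gives
$$
\prod_\alpha\exp(t_\alpha Y_\alpha)\equiv1+\log x\pmod{p^{2(j-a)-1}}.
$$
Since $2(j-a)-1\ge j+1$, we get $x\in\Theta_p(q)\mathcal K_p(j+1)$. The claim follows by iteration, as $\Theta_p(q)$ is closed.

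Consequently $[\mathcal K_p:\Theta_p(q)]\le p^{4ad'^2}$. The product over $p\mid q$ is at most $I^{4d'^2}$, which proves the lemma.
\end{proof}

\begin{prop}\label{indexbound}
If $H\in\mathsf U^+_r\cap\mathsf U^-_r$, then $[\Lambda:H\cap\Lambda]\le e^{O(r)}$.
\end{prop}

\begin{proof}
By Lemma \ref{heights}(4), $H\cap\bU\cap\Lambda$ contains $\dim V$ elements of length $O(r)$ whose images form a basis of $V$. Let $\bU=\bU^{(1)}\supseteq\bU^{(2)}\supseteq\cdots$ be the lower central series.

The commutators of weight $j$ in these elements span $\bU^{(j)}/\bU^{(j+1)}$. Their coordinates in a fixed basis of the lattice $(\bU^{(j)}\cap\Lambda)/(\bU^{(j+1)}\cap\Lambda)$ are integers of size $e^{O(r)}$. So they generate a sublattice of index at most $e^{O(r)}$. Multiplying over $j$, we find that $H\cap\bU\cap\Lambda$ has index $q_+\le e^{O(r)}$ in $\bU\cap\Lambda$. Define $q_-$ in the same way for $\bU^-$.

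A subgroup of finite index $q$ in a nilpotent group is subnormal, so it contains all $q$--th powers. Hence $H\cap\Lambda$ contains the image of $\Theta(q_+q_-)$. The conclusion follows from Lemma \ref{polyindex}.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{completion}

By Propositions \ref{generic}, \ref{parloops}, \ref{uniloops} and Lemma \ref{forcing}(1), the property $\mathsf N$ forces each of $\mathsf Z$, $\mathsf U^+$ and $\mathsf U^-$. The measures involved are different, so we must still obtain the three conclusions together.

Define $\mathsf V^\pm_r$ to be the set of subgroups $H\in\mathsf N_r$ such that $H^g\in\mathsf U^\pm_r$ for some $g\in\Lambda\cap B_r$. Since $\mathsf U^\pm_r\subseteq\mathsf V^\pm_r$, we have $\mathsf N\forces\mathsf V^\pm$. The properties $\mathsf V^\pm$ are stable. So is $\mathsf Z$, because conjugation preserves the degree of a polynomial. Also $\mathsf Z_r\subseteq\mathsf N_r$, since $D\ge1$. Two applications of Lemma \ref{forcing}(2) give
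$$
\mathsf N\forces\mathsf Z\cap\mathsf V^+\cap\mathsf V^- .
$$
Theorem \ref{main} therefore follows from the next lemma.

\begin{lem}
If $H\in\mathsf Z_r\cap\mathsf V^+_r\cap\mathsf V^-_r$, then $[\Lambda:H\cap\Lambda]\le e^{O(r)}$.
\end{lem}

\begin{proof}
Choose $g_\pm\in\Lambda\cap B_r$ with $H^{g_\pm}\in\mathsf U^\pm_r$. The polynomial $x\mapsto f_0(g_-^{-1}xg_+)$ has degree at most $D$ and is not identically zero on $\bG$. So it is nonzero at some $h\in H\cap B_r$. By the choice of $f_0$ and Lemma \ref{heights}(2),
$$
g_-^{-1}hg_+=vp,\qquad v\in\bU^-(\Q),\quad p\in\bP(\Q),\quad|v|,|p|=O(r).
$$
Set $g=g_-v=hg_+p^{-1}$. Then $|g|=O(r)$ and
$$
H^g=v^{-1}H^{g_-}v=p\,H^{g_+}p^{-1}.
$$
As $v$ normalizes $\bU^-$ and $p$ normalizes $\bU$, the group $H^g$ lies in $\mathsf U^+_s\cap\mathsf U^-_s$ for some $s=O(r)$. By Proposition \ref{indexbound}, $H\cap g\Lambda g^{-1}$ has index at most $e^{O(r)}$ in $g\Lambda g^{-1}$.

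Finally, $g\Lambda g^{-1}$ contains the principal congruence subgroup of $\Lambda$ of level $\den(g)^2$. This subgroup has index at most $e^{O(r)}$ in $\Lambda$, and $H$ meets it in a subgroup of index at most $e^{O(r)}$. The lemma follows.
\end{proof}

\end{document}
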